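\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\pl}{\operatorname{pl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title[Isomorphism of types with sums]{Isomorphism of types in the
$\lambda$-calculus with sums is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two types built from atoms and $1$ by product, sum and arrow are
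isomorphic in the typed $\lambda$-calculus if and only if they have the
same number of elements whenever the atoms denote finite nonempty sets.
Isomorphism of such types is therefore decidable. For this signature the
result settles the questions left open by Fiore, Di Cosmo and Balat in
2002.
\end{abstract}

\maketitle

\section{Introduction}

The background needed is the simply typed $\lambda$-calculus with
products and sums, together with the language of categories, both as
in~\cite{LS}.

B\"ohm~\cite{Bohm} regards the combinators as a monoid under composition.
From his separation method he deduces that the equation
$\Delta\circ F\circ\nabla=\mathrm I$ can be solved whenever $F$ is a
normal form that uses its argument. The natural sequel is to ask which
terms have a two-sided inverse. Dezani~\cite{Dezani} answered this for
$\beta\eta$-normal forms, and the question is still studied for other
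$\lambda$-theories~\cite{BDMS}.

In a typed calculus the question becomes: between which types does an
invertible term exist? Such types are called isomorphic. They carry the
same data, and a program for one can be converted into a program for the
other with no loss.

There is an evident obstruction. Read a type as an arithmetical
expression, with the arrow as exponentiation. This expression counts the
elements of the type when the atoms denote finite sets, so isomorphic
types give an identity of arithmetic. For products and arrows there is no
other obstruction. This was proved by Soloviev~\cite{Soloviev} and, by
means of Dezani's theorem, by Bruce, Di Cosmo and Longo~\cite{BDL}. In
that case the identities all follow from a few familiar ones, which are
plainly isomorphisms.

With sums this argument is no longer available. Answering a question of
Tarski, Wilkie~\cite{Wilkie} found a true identity that does not follow
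from the laws taught in school, and Gurevi\v{c}~\cite{Gurevic} showed that
no finite list of identities suffices. Fiore, Di Cosmo and
Balat~\cite{FDB} realised identities of the Wilkie--Gurevi\v{c} kind by
invertible terms, and concluded that type isomorphism is not finitely
axiomatisable either. They left open whether every identity is an
isomorphism, and whether isomorphism is decidable. Ilik~\cite{Ilik}
obtained decidability for a subclass of types, and for all types when the
atoms are interpreted as finite sets. To our knowledge the two questions
have remained open for the $\lambda$-calculus itself.

Theorem~\ref{thm:main} answers the first and Corollary~\ref{cor:dec} the
second, both affirmatively.

One can read the theorem as a separation result for types. Either two
types are isomorphic, or suitable finite sets, substituted for the atoms,
tell them apart by their size alone. One can also read it as a statement
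about bijective proofs. If two constructions made of sums, products and
function spaces always yield finite sets of equal size, then a single
program is a bijection between them. That program never compares or
enumerates elements of the atoms, and it works equally for infinite sets.

Corollary~\ref{cor:cancel} gives the cancellation laws, and shows that two
types which are retracts of each other are isomorphic.
Corollary~\ref{cor:rules} shows that isomorphism is generated by the
eleven school identities and two rules of inference, although no finite
set of identities generates it. Corollary~\ref{cor:zero} admits the empty
type, provided the atoms are inhabited.

Without this proviso the empty type is not covered, and counting no longer
suffices~\cite{FDB}. We conjecture that isomorphism is decidable in that
case too.

\section{Syntactic notations}

Fix atoms $X_1,\dots,X_m$ with $m\geqslant1$. The \emph{types} are
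\[
  A,B \;::=\; X_i \;\mid\; 1 \;\mid\; A+B \;\mid\; A\times B \;\mid\; B^A .
\]
Here $B^A$ is the function type $A\to B$. We call it a \emph{power}, with
\emph{exponent} $A$. Atoms and $1$ have \emph{order} $0$. The order of a
sum or product is the larger of the two orders, and that of $B^A$ is
$\max(\operatorname{ord}B,\,1+\operatorname{ord}A)$.

Between terms, $=$ means $\beta\eta$-convertibility, including the full
$\eta$-rule for sums. Thus the equations are those of a cartesian closed
category with binary coproducts. We write $A\cong B$ if there are closed
terms $\nabla:A\to B$ and $\Delta:B\to A$ with
\[
  \Delta\circ\nabla=\mathrm I,\qquad \nabla\circ\Delta=\mathrm I .
\]

Replacing each $X_i$ by a real variable $x_i$ turns a type $A$ into a
positive analytic function $|A|$ on $(0,\infty)^m$. Its values on
$[1,\infty)^m$ are at least $1$. The \emph{school identities} are
\begin{gather*}
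  x+y=y+x,\qquad (x+y)+z=x+(y+z),\qquad x1=x,\\
  xy=yx,\qquad (xy)z=x(yz),\qquad x(y+z)=xy+xz,\\
  1^x=1,\qquad x^1=x,\qquad (xy)^z=x^zy^z,\qquad (x^y)^z=x^{yz},\qquad
  x^{y+z}=x^yx^z .
\end{gather*}
Each of them is an isomorphism of types, and $\cong$ is a congruence.

A \emph{monomial} is a type built by $\times$ from $1$, atoms and powers.
A type is \emph{reduced} if every exponent $U$ occurring in it is a
monomial with $|U|\neq1$. The school identities transform every type into
a reduced one. Indeed, working from the inside out, write each exponent as
a sum of monomials and apply $x^{y+z}=x^yx^z$. Then remove the exponents
with $|U|=1$ by means of $x^1=x$. This is possible because a type with
value $1$ at $(2,\dots,2)$ is $1$, a product of two such types, or a power
of such a type, and so is equal to $1$ by the school identities.

We shall use three published results.

\begin{enumerate}[(F1)]
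\item (Dougherty and Subrahmanyam~\cite{DS}, Scherer~\cite{Scherer}.) Two
closed terms of the same type that have the same denotation under every
interpretation of the atoms by sets are convertible.\footnote{The calculus
of~\cite{Scherer} also has an empty type. This adds no equations between
our terms, since one can adjoin a strict initial object to any cartesian
closed category with binary coproducts, fully and preserving the
structure.}

\item (Hardy~\cite{Hardy}.) A function of one variable built from real
constants by field operations, $\exp$ and $\log$, and defined for large
arguments, is eventually zero or eventually nonzero. Apply this to one
variable at a time and use analyticity: if $|A|$ and $|B|$ agree at all
tuples of integers $\geqslant2$, then $|A|=|B|$.

\item (Ax~\cite[Theorem~3]{Ax}.) Let $\mathbb F$ be a field of
characteristic zero with derivations $\partial_1,\dots,\partial_m$ and
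field of constants $C$. Let $y_1,\dots,y_N\in\mathbb F$ be linearly
independent over $\QQ$ modulo $C$, and let
$z_1,\dots,z_N\in\mathbb F^\times$ satisfy
$\partial_\mu y_\nu=\partial_\mu z_\nu/z_\nu$ for all $\mu,\nu$. Then
\[
 \trdeg_C C(y_1,\dots,y_N,z_1,\dots,z_N)\geqslant
 N+\operatorname{rank}(\partial_\mu y_\nu).
\]
For us $\mathbb F$ is the field of quotients of analytic functions on
$(0,\infty)^m$, and $C=\RR$.
\end{enumerate}

\begin{theorem}\label{thm:main}
For all types $A$ and $B$ the following are equivalent:
\begin{enumerate}
\item $A\cong B$;
\item $|A|(n_1,\dots,n_m)=|B|(n_1,\dots,n_m)$ for all positive integers
$n_1,\dots,n_m$.
\end{enumerate}
\end{theorem}

Its principal consequence is the following.

\begin{corollary}\label{cor:dec}
Isomorphism of types is decidable. Given $A$ and $B$, an algorithm returns
one of the following:
\begin{enumerate}
\item mutually inverse terms $\nabla:A\to B$ and $\Delta:B\to A$;
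\item positive integers at which $|A|$ and $|B|$ differ.
\end{enumerate}
\end{corollary}

To obtain the corollary, enumerate pairs of terms with derivations of the
two inverse laws, and at the same time enumerate tuples of integers. By
the theorem exactly one of the two searches succeeds. Condition (2) of the
theorem was already known to be decidable; see Macintyre~\cite{Mac}.

\section{Proof method of Theorem~\ref{thm:main}}

That (1) implies (2) is seen by interpreting the atoms as finite sets. For
the converse, the plan is to obtain the identities missing from the school
list by cancelling common factors.

Lov\'asz~\cite{Lov67,Lov71,Lov72} showed how to cancel factors by counting
morphisms. His method needs finite sets of morphisms, and the
$\lambda$-calculus does not have them: the terms
$\langle f,x\rangle\mapsto f^n(x)$ are all distinct. We therefore keep
only certain \emph{local} maps. In a local map, the arguments at which the
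input is consulted are computed from the arguments supplied to the output,
and never from answers given by the input.

There are only finitely many local maps between two types, and all are
$\lambda$-definable (Lemma~\ref{lem:local}). Local isomorphism therefore
admits cancellation (Lemma~\ref{lem:cancel}). Finally, any equivalence of
types that obeys the school laws and admits cancellation identifies all
reduced types with the same function (Lemma~\ref{lem:algebra}).

The category of local maps is the new ingredient. The counting in
Lemma~\ref{lem:cancel} is Lov\'asz's. The use of differential algebra to
analyse exponential identities, as in Lemma~\ref{lem:algebra}, goes back
to Macintyre~\cite{Mac} and Wilkie~\cite{Wilkie}.

\section{Local isomorphism}

We begin with the identity that shows why cancellation is wanted.

\begin{ex}\label{ex:wilkie}
Write products by juxtaposition, with $X^2$ for $X\times X$ and so on. Put
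\[
 G_1=1+X,\quad G_2=1+X+X^2,\quad G_3=1+X^3,\quad G_4=1+X^2+X^4 .
\]
Wilkie's identity is
\begin{equation}\label{eq:wilkie}
 (G_1^Y+G_2^Y)^X\,(G_3^X+G_4^X)^Y=(G_1^X+G_2^X)^Y\,(G_3^Y+G_4^Y)^X .
\end{equation}
The school identities give $G_1G_4=G_2G_3$, hence
$(G_1^Y+G_2^Y)G_3^Y=G_1^Y(G_3^Y+G_4^Y)$, and so
\[
 (G_1^Y+G_2^Y)^X\,G_3^{XY}=G_1^{XY}\,(G_3^Y+G_4^Y)^X .
\]
The same holds with the exponents $X$ and $Y$ exchanged. Multiplying the
two equations crosswise yields \eqref{eq:wilkie} with an extra factor
$(G_1G_3)^{XY}$ on both sides.
\end{ex}

A \emph{polynomial} $P$ is a finite nonempty set of \emph{shapes}. Each
shape $\sigma$ has a finite set $\pl(\sigma)$ of \emph{places}, and each
place has a sort in $\{1,\dots,m\}$. A morphism $P\to Q$ assigns to each
shape $\sigma$ of $P$ a shape $\tau$ of $Q$ and a sort-preserving map
$\pl(\tau)\to\pl(\sigma)$. These are finite containers in the sense
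of~\cite{AAG}. A single shape is itself regarded as a polynomial.

Polynomials form a category $\PP$ with finite hom-sets. A product is
formed by pairing shapes and taking disjoint unions of places, and a sum
by taking the disjoint union of the sets of shapes. Products distribute
over sums. When the atoms are interpreted by sets, an \emph{element} of
$P$ is a shape together with an entry at each place, the entry at a place
of sort $i$ being a member of $X_i$. Morphisms act on elements in the
obvious way.

We define categories $\CC_h$ by recursion on $h$, together with the proof
of Lemma~\ref{lem:local}. The category $\CC_{-1}$ has only the object $1$
and its identity. Let $h\geqslant0$ and put $\UU=\CC_{h-1}$. For a type
$A$ of order at most $h$ and an object $w$ of $\UU$, define the polynomial
$A[w]$ as follows. The polynomial $1[w]$ has one shape and no places,
$X_i[w]$ has one shape with one place of sort $i$, and
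\begin{gather*}
 (A+B)[w]=A[w]+B[w],\qquad (A\times B)[w]=A[w]\times B[w],\\
 (B^U)[w]=\prod_{g\in\UU(w,U)}B[w].
\end{gather*}
A morphism $\pi:w'\to w$ of $\UU$ induces $A[\pi]:A[w']\to A[w]$. This is
the identity for atoms and $1$, it is defined componentwise for sums and
products, and for powers it is given by
\begin{equation}\label{eq:restrict}
 \pr_g\circ (B^U)[\pi]=B[\pi]\circ\pr_{g\pi}\qquad(g\in\UU(w,U)).
\end{equation}
Thus $A[-]$ is a functor $\UU\to\PP$. We say that a shape $\sigma'$ of
$A[w']$ \emph{lies over} $\sigma$, along $\pi$, if $A[\pi]$ sends
$\sigma'$ to $\sigma$.

The objects of $\CC_h$ are the types of order at most $h$. Its morphisms
$A\to B$, the \emph{local maps}, are the natural transformations
$A[-]\to B[-]$.

\begin{ex}
Let $h=1$ and let $X,Y$ be atoms. There are two morphisms
$Y\times Y\to Y$ in $\CC_0$, so $(X^Y)[Y\times Y]$ has one shape and two
places. They record the values of a function at the two coordinates of a
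given pair.

There is no morphism $1\to X$ in $\CC_0$, so $(X^X\times X)[1]$ has a
single place. Hence the only local map $X^X\times X\to X$ is the second
projection. In particular evaluation is not local.
\end{ex}

\begin{lemma}\label{lem:local}
Let $h\geqslant0$.
\begin{enumerate}[(i)]
\item The hom-sets of $\CC_h$ are finite. The type $1$ is terminal,
$A\times B$ is a product, and its projections are epimorphisms.
\item To each morphism $A\to B$ of $\CC_h$ one can attach a closed term of
type $A\to B$. This can be done so that, under every interpretation of the
atoms by sets, identities, composites and projections denote identities,
composites and projections.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume both statements for $\UU$ when $h>0$. When $h=0$ there are
no powers, and the only object $w$ is $1$.

\smallskip
(i) Products of functors are computed pointwise. A projection
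$P\times Q\to P$ in $\PP$ is surjective on shapes and injective on places,
hence epic. This gives the assertions on products.

Define a finite set $W(B)$ of objects of $\UU$ by $W(1)=W(X_i)=\{1\}$ and
\begin{gather*}
 W(A+B)=W(A\times B)=W(A)\cup W(B),\\
 W(B^U)=\{1\}\cup\{U\times w':w'\in W(B)\}.
\end{gather*}
We claim that, for each $w$, the maps $B[\pi]$ with $\pi:w\to w'$ and
$w'\in W(B)$ are jointly monic. The proof is by induction on $B$, and is
clear for atoms, $1$ and products. For a sum, the map to $w'=1$ determines
the summand, and the induction hypothesis applies within it. For a power,
\eqref{eq:restrict} gives, for $g:w\to U$ and $\pi:w\to w'$,
\[
 B[\pi]\circ\pr_g=B[\pr_2]\circ\pr_{\pr_1}\circ(B^U)[\langle g,\pi\rangle],
\]
and the maps on the left are jointly monic by induction.

A local map $\varphi:A\to B$ satisfies
$B[\pi]\circ\varphi_w=\varphi_{w'}\circ A[\pi]$. By the claim it is
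determined by its components at the objects of $W(B)$, for which there are
finitely many choices.

\smallskip
(ii) Fix an interpretation; the terms constructed below will not depend on
it. We write $a\in A$ for an element of the set denoted by $A$. For a
morphism $g$ of $\UU$, we write $gc$ for the value at $c$ of the function
attached to $g$.

\smallskip\noindent\emph{Tables.}
For $a\in A$ and $c\in w$ define an element $a[c]$ of $A[w]$, the
\emph{table} of $a$ at $c$. For atoms and $1$ it is $a$ itself, for sums
and products it is formed componentwise, and for $a\in B^U$ it is
\[
 a[c]=\bigl(a(gc)[c]\bigr)_{g\in\UU(w,U)} .
\]
Induction on $A$ gives
\begin{equation}\label{eq:table}
 A[\pi](a[c'])=a[\pi c']\qquad(\pi:w'\to w,\ c'\in w').
\end{equation}

An element is determined by its tables, again by induction on the type.
For a sum, the table for $w=1$ shows the summand. For a power, $a(d)[c]$
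is recovered from $a[(d,c)]$ by taking the component of index $\pr_1$ and
applying $B[\pr_2]$.

It is therefore enough to find, for each local map $\varphi:A\to B$, a
closed term whose denotation $f$ satisfies
\begin{equation}\label{eq:realise}
 f(a)[c]=\varphi_w(a[c])\qquad\text{for all $a$, $w$ and $c\in w$.}
\end{equation}
Indeed \eqref{eq:realise} determines $f$, and the assertions about
identities, composites and projections follow from this uniqueness.

\smallskip\noindent\emph{Reading the input.}
For a shape $\sigma$ of $A[w]$ define a type $A_\sigma$. It is $A$ if $A$
is an atom or $1$. Otherwise put
\begin{gather*}
 (A\times B)_{(\sigma,\tau)}=A_\sigma\times B_\tau,\qquad
 (B^U)_{(\sigma_g)_g}=B^U\times\prod_g B_{\sigma_g},\\
 (A_1+A_2)_\sigma=(A_i)_\sigma\quad\text{if $\sigma$ is a shape of $A_i[w]$.}
\end{gather*}
If $a[c]$ has shape $\sigma$, the same recursion defines an element
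$a_c\in A_\sigma$. The clause for powers is
$a_c=\bigl(a,(a(gc)_c)_g\bigr)$. The entry of $a[c]$ at a given place is
obtained from $a_c$ by projections.

There is a term
\[
 \mathsf{open}:A\times w\to\sum_\sigma A_\sigma
\]
sending $(a,c)$ to $a_c$, in the summand indexed by the shape of $a[c]$.
It is built by induction on $A$. For a power, apply the term for $B$ to
$(a(gc),c)$ for each of the finitely many $g$, and distribute the product
over the sums.

Now let $\pi:w_1\to w$ be epic and let $\sigma$ be a shape of $A[w]$. Then
some shape lies over $\sigma$, and there is a term
\[
 \mathsf{extend}:A_\sigma\times w_1\to
 \sum_{\sigma_1\text{ over }\sigma}A_{\sigma_1}
\]
with the following property. Whenever $a[\pi c_1]$ has shape $\sigma$, it
sends $(a_{\pi c_1},c_1)$ to $a_{c_1}$, in the summand indexed by the
shape of $a[c_1]$.

In the induction on $A$, only the case of a power needs comment. As $\pi$
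is epic, each $g_1\in\UU(w_1,U)$ has the form $g\pi$ for at most one $g$.
If $g_1=g\pi$, apply $\mathsf{extend}$ for $B$ to the stored component of
index $g$. Otherwise apply $\mathsf{open}$ for $B$ to $(a(g_1c_1),c_1)$,
using the stored function $a$. Then distribute. The tuples of shapes that
arise are exactly those lying over $\sigma$.

\smallskip\noindent\emph{Writing the output.}
Let $\sigma$ be a shape of $A[w]$. A \emph{$B$-rule at $(w,\sigma)$} is a
family of morphisms $\psi_{\pi,\sigma'}:\sigma'\to B[w']$ of $\PP$, one
for each $\pi:w'\to w$ and each $\sigma'$ over $\sigma$, such that
\begin{equation}\label{eq:rule}
 B[\rho]\circ\psi_{\pi\rho,\sigma''}=\psi_{\pi,\sigma'}\circ A[\rho]|_{\sigma''}
\end{equation}
whenever $\rho:w''\to w'$ and $\sigma''$ lies over $\sigma'$.

We claim that for every such rule there is a term
$t:A_\sigma\times w\to B$ with the following property. If $a[c]$ has shape
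$\sigma$ and $b=t(a_c,c)$, then
\begin{equation}\label{eq:claim}
 b[c']=\psi_{\pi,\sigma'}(a[c'])
\end{equation}
for all $\pi:w'\to w$ and all $c'\in w'$ with $\pi c'=c$. Here $\sigma'$
is the shape of $a[c']$, which lies over $\sigma$ by \eqref{eq:table}. We
argue by induction on $B$, for all $w$ and $\sigma$ at once. The cases of
$1$ and of products are immediate.

If $B$ is an atom, $\psi_{\id,\sigma}$ selects a place of $\sigma$. Let
$t$ return the entry at that place. Then \eqref{eq:claim} follows from
\eqref{eq:table} and \eqref{eq:rule}.

If $B=B_1+B_2$, then $\psi_{\id,\sigma}$ lands in one summand $B_i[w]$. By
\eqref{eq:rule} every $\psi_{\pi,\sigma'}$ lands in $B_i[w']$, with the
same $i$. So $\psi$ is a $B_i$-rule, and we compose its term with the
injection.

If $B=B_0^U$, put $w_1=w\times U$. For each shape $\sigma_1$ over $\sigma$
along $\pr_1$, the formula
\[
 \psi^{\sigma_1}_{\rho,\sigma'}=\pr_{\pr_2\rho}\circ\psi_{\pr_1\rho,\sigma'}
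 \qquad(\rho:w'\to w_1)
\]
defines a $B_0$-rule at $(w_1,\sigma_1)$, by \eqref{eq:restrict} and
\eqref{eq:rule}. Let $t^{\sigma_1}$ be its term. Since $\pr_1$ is epic, we
may put
\[
 t(z,c)=\lambda d.\ \mathsf{case}\ \mathsf{extend}(z,(c,d))\ \mathsf{of}\
 \bigl\{(\sigma_1,z_1)\mapsto t^{\sigma_1}(z_1,(c,d))\bigr\}.
\]
The component of index $g$ of $b[c']$ is $b(gc')[c']$. Apply the induction
hypothesis with $d=gc'$ and $\rho=\langle\pi,g\rangle$. It shows that this
component is $\pr_g(\psi_{\pi,\sigma'}(a[c']))$, which proves the claim.

Finally, a local map $\varphi:A\to B$ restricts to a $B$-rule at
$(1,\sigma)$ for each shape $\sigma$ of $A[1]$. Apply $\mathsf{open}$ with
$w=1$, and in the branch $\sigma$ use the term of that rule. The resulting
term satisfies \eqref{eq:realise}.
\end{proof}

We now isolate the properties of local isomorphism that will be needed.
Suppose that for each $h\geqslant0$ an equivalence relation $\approx_h$ is
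given on the types of order at most $h$. Call this family
\emph{arithmetical} if the following conditions hold for every $h$.
\begin{enumerate}[({A}1)]
\item If $A\approx_hB$, then $|A|=|B|$.
\item The relation $\approx_h$ is a congruence for $+$ and $\times$, and
satisfies the first six school identities.
\item Let $U,U'$ have order less than $h$. If $S\approx_hT$ and
$U\approx_{h-1}U'$, then $S^U\approx_hT^{U'}$. Moreover, for
$h\geqslant1$,
\begin{gather*}
 1^U\approx_h1,\qquad S^1\approx_hS,\\
 (S\times T)^U\approx_hS^U\times T^U,\qquad (S^U)^{U'}\approx_hS^{U\times U'}.
\end{gather*}
\item If $A\times C\approx_hB\times C$, then $A\approx_hB$. The same
conclusion holds if $A\times\dots\times A\approx_hB\times\dots\times B$
with $N\geqslant1$ factors on each side.
\end{enumerate}
The identity $x^{y+z}=x^yx^z$ is not required. It serves only to make
types reduced.

\begin{lemma}\label{lem:cancel}
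The relations ``isomorphic in $\CC_h$'' form an arithmetical family.
\end{lemma}

\begin{proof}
Condition (A1) follows from Lemma~\ref{lem:local}(ii), applied to finite
sets, and (F2). Condition (A2) holds pointwise in $\PP$, naturally in $w$.

For (A3), an isomorphism $S\to T$ acts on each factor of $(S^U)[w]$, and
an isomorphism $U\to U'$ in $\UU$ reindexes the factors naturally in $w$.
The four laws follow from the definition of $(S^U)[w]$, because $\UU(w,1)$
is a singleton and $\UU(w,U\times U')=\UU(w,U)\times\UU(w,U')$.

For (A4) we consider the two hypotheses together. If $A\times C$ and
$B\times C$ are isomorphic, put $D=X_1\times\dots\times X_m$. There is
then a local map $D\to C$, built by induction on $C$ from projections,
pairings, injections and the diagonals $S\to S^U$. If instead the $N$-fold
products are isomorphic, put $D=1$.

\smallskip\noindent\emph{Counting.}
We first show that $A\times D$ and $B\times D$ are isomorphic. Let
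$\mathcal D$ be the full subcategory of $\CC_h$ on these two objects. For
any object $E$ of $\CC_h$, let $\widehat E$ be the presheaf $\CC_h(-,E)$
restricted to $\mathcal D$. By Lemma~\ref{lem:local}(i) it is a finite
many-sorted algebra with unary operations. The assignment
$E\mapsto\widehat E$ preserves products.

Write $\hom(Z,Z')$ for the number of homomorphisms between two finite
presheaves. Let $Z$ be a finite presheaf equipped with a homomorphism
$Z\to\widehat D$. Under the first hypothesis we have
\[
 \hom(Z,\widehat A)\hom(Z,\widehat C)=\hom(Z,\widehat B)\hom(Z,\widehat C),
 \qquad \hom(Z,\widehat C)\neq0 .
\]
Under the second we have $\hom(Z,\widehat A)^N=\hom(Z,\widehat B)^N$. In
both cases $\hom(Z,\widehat A)=\hom(Z,\widehat B)$. Equivalently, $Z$ has
as many homomorphisms over $\widehat D$ into $\widehat A\times\widehat D$
as into $\widehat B\times\widehat D$.

A homomorphism over $\widehat D$ factors uniquely as a quotient map
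$Z\to Z/\theta$ followed by an injective homomorphism over $\widehat D$.
Here $\theta$ is a congruence contained in the kernel of
$Z\to\widehat D$. By induction on the size of $Z$, the numbers of
\emph{injective} homomorphisms over $\widehat D$ therefore agree as well.

Taking for $Z$ each of $\widehat A\times\widehat D$ and
$\widehat B\times\widehat D$, we see that each embeds in the other. Being
finite, they are isomorphic. By the Yoneda lemma for $\mathcal D$, so are
$A\times D$ and $B\times D$.

\smallskip\noindent\emph{Removing an atom.}
It remains to show that an isomorphism
$\varphi:A\times X_i\to B\times X_i$ yields an isomorphism $A\to B$. For
each $w$, the component $\varphi_w$ consists of a bijection
$\sigma\mapsto\tau$ from the shapes of $A[w]$ to those of $B[w]$, together
with sort-preserving bijections
\[
 \alpha:\pl(\tau)\sqcup\{*\}\to\pl(\sigma)\sqcup\{*\}.
\]
The place $*$ belongs to the factor $X_i$. For $p\in\pl(\tau)$ put
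\[
 \alpha'(p)=\begin{cases}
   \alpha(p)&\text{if }\alpha(p)\neq*,\\
   \alpha(*)&\text{if }\alpha(p)=*.
 \end{cases}
\]
Then $\alpha'$ is a sort-preserving bijection $\pl(\tau)\to\pl(\sigma)$,
so we obtain an isomorphism $A[w]\to B[w]$.

The maps on places induced by a morphism of $\UU$ send $*$, and nothing
else, to $*$. They commute with the bijections $\alpha$, and hence with
the bijections $\alpha'$. So these isomorphisms are natural in $w$.
\end{proof}

\begin{ex}[Continuation of Example~\ref{ex:wilkie}]
The calculation in Example~\ref{ex:wilkie} used only (A2) and (A3), with
$h=1$. By (A4) the two sides of \eqref{eq:wilkie} are isomorphic in
$\CC_1$, and Lemma~\ref{lem:local} turns this isomorphism into a pair of
terms.
\end{ex}

The last lemma says that every identity can be reached by such
calculations.

\begin{lemma}\label{lem:algebra}
Let $(\approx_h)$ be an arithmetical family. If $A$ and $B$ are reduced
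types of order at most $h$ and $|A|=|B|$, then $A\approx_hB$.
\end{lemma}

\begin{proof}
We use induction on $h$ and write $\approx$ for $\approx_h$.

List the powers occurring in $A$ and $B$ as $E_1,\dots,E_n$, so that
proper subexpressions come first. Write $E_j=S_j^{U_j}$, and let
$e_j,s_j,u_j$ be the functions of $E_j,S_j,U_j$. A \emph{$j$-type} is a
type built from $1$, the atoms and $E_1,\dots,E_j$ by $+$ and $\times$. A
\emph{$j$-monomial} is one built from them by $\times$ alone. Thus $S_j$
is a $(j-1)$-type, $U_j$ is a $(j-1)$-monomial, and $A,B$ are $n$-types.

The $\approx$-classes form a commutative monoid under $\times$. Let $\VV$
be its group of fractions tensored with $\QQ$, written additively, and let
$[T]\in\VV$ be the image of the type $T$. By (A4),
\begin{equation}\label{eq:faithful}
 [T]=[T']\quad\text{implies}\quad T\approx T' .
\end{equation}
By (A1), the assignment $[T]\mapsto\log|T|$ extends to a linear map on
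$\VV$.

Let $u$ be a product of some of the functions $u_j$, with repetitions
allowed. Then $u=|U|$ for a reduced type $U$ of order less than $h$. By
the induction hypothesis, $U$ is unique up to $\approx_{h-1}$. By (A3),
the formula $u\cdot[T]=[T^U]$ therefore defines a linear action on $\VV$
of the monoid of these functions. In particular
\begin{equation}\label{eq:action}
 [E_j]=u_j\cdot[S_j].
\end{equation}

Let $L_j$ be the rational vector space spanned by the functions
\begin{equation}\label{eq:gens}
 \log x_1,\dots,\log x_m,\qquad \log e_l\ \ (l<j),\qquad
 \log s_l\ \ (l\leqslant j).
\end{equation}
By induction on $j=0,\dots,n$ we construct sets
$I_j\subseteq\{1,\dots,j\}$ with three properties.
\begin{enumerate}[(a)]
\item The functions $x_1,\dots,x_m$ and $e_i$ ($i\in I_j$) are
algebraically independent over $\RR$.
\item Each $[E_l]$ with $l\leqslant j$ is a rational linear combination of
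$[X_1],\dots,[X_m]$ and the $[E_i]$ with $i\in I_j$.
\item For $i\in I_j$ we have $\log e_i\notin L_i+\RR$.
\end{enumerate}
Properties (a) and (b) imply a fourth.
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item Distinct functions of $j$-monomials are linearly independent over
$\RR$. Two $j$-types with the same function are related by $\approx$.
\end{enumerate}
Indeed, by (b), for each $j$-monomial $M$ we can write $[M]$ as a rational
combination of the vectors named there. Then $|M|$ is the corresponding
product of rational powers of the functions in (a). Products with
different exponents are linearly independent over $\RR$, as one sees by
passing to roots of a common order. This gives the first assertion. By
\eqref{eq:faithful}, it also shows that $j$-monomials with the same
function are related by $\approx$. By (A2), every $j$-type is related to a
sum of $j$-monomials, and the second assertion follows.

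Property (d) for $j=n$ is the lemma. We start with $I_0=\varnothing$. Let
$j\geqslant1$, suppose that $I=I_{j-1}$ has been constructed, and put
\begin{gather*}
 K=\RR(x_1,\dots,x_m,e_1,\dots,e_{j-1}),\qquad
 R=\QQ[u_1,\dots,u_j]\subseteq K,\\
 L=L_j,\qquad \overline L=L/(L\cap\RR).
\end{gather*}
By (a) and (b), $\trdeg_\RR K=m+|I|$. By (d), the distinct products of
$u_1,\dots,u_j$ form a basis of $R$ over $\QQ$ and remain independent over
$\RR$. In particular $R$ acts on $\VV$. All tensor products below are over
$\QQ$.

\smallskip\noindent\emph{The linear relations between logarithms.}
Consider the $K$-linear map
\[
 \mu:K\otimes\overline L\to\mathbb F/K,\qquad k\otimes y\mapsto ky,
\]
where $\mathbb F/K$ is the quotient of vector spaces over $K$. Its kernel
contains the elements
\[
 \rho_i=1\otimes\log e_i-u_i\otimes\log s_i\qquad(i\in I).
\]
By (c), for each $i\in I$ there is a linear form $v_i:\overline L\to\QQ$
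that vanishes on the image of $L_i$ and takes the value $1$ at $\log e_i$.
Extend it $K$-linearly to $K\otimes\overline L$. For $l\in I$ we have
$v_i(\rho_l)=0$ if $l<i$, $v_i(\rho_i)=1$, and $v_i(\rho_l)\in R$ if
$l>i$. This triangular form shows that the $\rho_i$ are linearly
independent over $K$. It also shows that
\begin{equation}\label{eq:integral}
 \sum_{i\in I}k_i\rho_i\in R\otimes\overline L
 \quad\text{implies}\quad k_i\in R\ \text{ for all }i\in I .
\end{equation}

Choose among the functions \eqref{eq:gens} a basis $y_1,\dots,y_N$ of
$\overline L$, and put $K'=K(y_1,\dots,y_N)$. Each $\exp y_\nu$ lies in
$K$. The Jacobian matrix of the $y_\nu$ has rank $m$, since $L$ contains
$\log x_1,\dots,\log x_m$.

Let $d$ be the dimension of the image of $\mu$. Then $d\leqslant N-|I|$,
and $K'$ is generated over $K$ by $d$ elements. Hence (F3) gives
\[
 N+m\leqslant\trdeg_\RR K'\leqslant m+|I|+d\leqslant N+m .
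\]
So $\trdeg_\RR K'=N+m$ and $d=N-|I|$. In particular \emph{the $\rho_i$
span the kernel of $\mu$}.

\smallskip\noindent\emph{Case 1: $\log e_j\notin L+\RR$.}
The function $\log e_j=u_j\log s_j$ belongs to $K'$. Applying (F3) to
$y_1,\dots,y_N,\log e_j$ gives $\trdeg_\RR K'(e_j)\geqslant N+m+1$. Thus
$e_j$ is transcendental over $K$, and $I_j=I\cup\{j\}$ satisfies (a), (b)
and (c).

\smallskip\noindent\emph{Case 2: $\log e_j-y$ is constant for some
$y\in L$.}
Then $u_j\otimes\log s_j-1\otimes y$ lies in the kernel of $\mu$. By
\eqref{eq:integral} it equals $\sum_ik_i\rho_i$ in $R\otimes\overline L$,
with all $k_i\in R$. Reading the same expressions in $R\otimes L$, we
obtain
\[
 u_j\otimes\log s_j-1\otimes y-\sum_ik_i\rho_i=\sum_u u\otimes c_u ,
\]
where $u$ runs over the basis of $R$ and $c_u\in L\cap\RR$.

Apply the map $k\otimes y'\mapsto ky'$ to both sides. It kills each
$\rho_i$, so $\sum_uc_uu$ is the constant $\log e_j-y$. Since the
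functions $u$ are independent over $\RR$, we get $c_u=0$ for $u\neq1$.
After replacing $y$ by $y+c_1$, we therefore have
\begin{equation}\label{eq:relation}
 u_j\otimes\log s_j-\sum_ik_i\rho_i=1\otimes y\qquad\text{in }R\otimes L .
\end{equation}

Let $\varepsilon:R\to\QQ$ give the coefficient of the basis element $1$.
Each $u_l$ is at least $1$ on $[1,\infty)^m$. It is not identically $1$
there, since $A$ and $B$ are reduced and $u_l$ is analytic. So no nonempty
product of the $u_l$ equals $1$, and $\varepsilon(ku_l)=0$ for all
$k\in R$. Applying $\varepsilon\otimes\id$ to \eqref{eq:relation} gives
\[
 y=-\sum_{i\in I}\varepsilon(k_i)\log e_i .
\]

Finally we transfer \eqref{eq:relation} to $\VV$. Each function in
\eqref{eq:gens} is $\log|T|$ for a specified $(j-1)$-type $T$. A rational
linear relation between them says that two products of these types have
the same function. By (d) for $j-1$, the two products are related by
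$\approx$. Hence there is a linear map $\kappa:L\to\VV$ with
$\kappa(\log|T|)=[T]$ for each of these types.

By \eqref{eq:action}, the map $R\otimes L\to\VV$ given by
$k\otimes y'\mapsto k\cdot\kappa(y')$ kills each $\rho_i$, and sends
$u_j\otimes\log s_j$ to $[E_j]$. So \eqref{eq:relation} yields
\[
 [E_j]=\kappa(y)=-\sum_{i\in I}\varepsilon(k_i)\,[E_i].
\]
Thus $I_j=I$ satisfies (a), (b) and (c). This completes the construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the implication from (2) to (1) remains. By (F2) we have $|A|=|B|$.
Using the school identities, we may suppose that $A$ and $B$ are reduced.
Let $h$ bound their orders. By Lemmas~\ref{lem:cancel}
and~\ref{lem:algebra} they are isomorphic in $\CC_h$.
Lemma~\ref{lem:local}(ii) provides terms $\nabla:A\to B$ and
$\Delta:B\to A$ that denote mutually inverse functions under every
interpretation. By (F1), $\Delta\circ\nabla=\mathrm I$ and
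$\nabla\circ\Delta=\mathrm I$.
\end{proof}

\section{Further developments of Theorem~\ref{thm:main} and
Corollary~\ref{cor:dec}}

We first return to one-sided inverses. The type $A$ is a \emph{retract} of
$B$ if there are closed terms $\nabla:A\to B$ and $\Delta:B\to A$ with
$\Delta\circ\nabla=\mathrm I$.

\begin{corollary}\label{cor:cancel}
Each of the following conditions implies $A\cong B$:
\begin{enumerate}
\item each of $A$ and $B$ is a retract of the other;
\item $A+C\cong B+C$, or $A\times C\cong B\times C$, or $A^C\cong B^C$,
for some type $C$;
\item $C^A\cong C^B$ for some type $C\not\cong1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first two cases, counting elements shows that $|A|$ and $|B|$ agree
at all tuples of positive integers. In the third, $|C|(2,\dots,2)>1$,
since otherwise $C\cong1$. As $|C|$ is nondecreasing in each variable on
$[1,\infty)^m$, the functions $|A|$ and $|B|$ agree at all tuples of
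integers $\geqslant2$, and (F2) applies. In every case
Theorem~\ref{thm:main} concludes the proof.
\end{proof}

By~\cite{FDB}, isomorphism has no finite axiomatisation by identities.
Wilkie's complete system for arithmetic~\cite{Wilkie} uses infinitely many
new function symbols. If rules of inference are allowed, a finite system
in the original language suffices for both.

\begin{corollary}\label{cor:rules}
We have $A\cong B$ if and only if $A=B$ can be derived from the eleven
school identities by equational logic and the two rules
\[
 \frac{S\times C=T\times C}{S=T},\qquad\qquad \frac{S^C=T^C}{S=T}.
\]
\end{corollary}

\begin{proof}
The identities and the rules are sound for positive real functions. So a
derivable equation is an isomorphism, by Theorem~\ref{thm:main}.

For the converse, derivability restricted to the types of order at most
$h$ gives an arithmetical family. The second half of (A4) is the second
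rule with $C=1+\dots+1$. If $A\cong B$, then $|A|=|B|$. Transform $A$ and
$B$ into reduced types by the school identities, and apply
Lemma~\ref{lem:algebra}.
\end{proof}

Lastly, add an empty type $0$ with its $\beta\eta$-rules, and adopt the
convention $0^0=1$ when counting.

\begin{corollary}\label{cor:zero}
In the calculus with $0$ and with a constant of each atomic type, two
types are isomorphic if and only if they have the same value at all tuples
of positive integers. This relation is decidable.
\end{corollary}

\begin{proof}
Necessity is again seen by interpreting the atoms as finite nonempty sets.

In this calculus every type $T$ without $0$ has a closed term. Hence there
is a map $0^T\to0$, and $0^T\cong0$ because the initial object is strict.
We also have $A+0\cong A$, $A\times0\cong0$ and $A^0\cong1$ for every $A$.
Working from the inside out, these laws effectively transform every type
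into $0$ or into a type without $0$. The latter never has value $0$, so
Theorem~\ref{thm:main} and Corollary~\ref{cor:dec} apply.
\end{proof}

The constants cannot be omitted from the first assertion. The type
$0^X+0^{(0^X)}$ has value $1$ at every natural number. Without a constant
of type $X$ it has no closed term, since $\neg X\vee\neg\neg X$ is not
intuitionistically provable, and so it is not isomorphic to $1$.

\end{document}
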